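\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[round]{natbib}
\usepackage[letterpaper,margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\Z{\mathcal{Z}}
\def\G{\mathcal{G}}
\def\bG{\mathbf{G}}
\def\EB{\mathsf{E}}
\def\CD{\mathsf{C}}
\def\sI{\mathsf{I}}
\def\sJ{\mathsf{J}}
\def\Reg{\textnormal{Reg}}
\def\KL{\textnormal{KL}}
\def\lfdr{\textnormal{lfdr}}
\def\e{\varepsilon}

\title{Empirical Bayes guarantees for fixed parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Empirical Bayes theory assumes that the parameters are drawn independently from a prior, while compound decision theory treats them as fixed. We show that the two problems have nearly the same minimax regret, for general models and loss functions. The compound regret for $n$ parameters is at most $L+53$ times the empirical Bayes regret with $n/(4L)$ observations, where $L$ is logarithmic in $n$ and in the Shannon capacity of the model. If the $\chi^2$ capacity is finite, both factors can be replaced by constants. No comparison of this kind is free of the model: we construct multiple testing problems whose empirical Bayes regret is polynomially small and whose compound regret is at least $1/8$. Over a wide range of sample sizes, our upper and lower bounds on the worst-case ratio agree up to absolute constants. As consequences, the frequentist local false discovery rate can be estimated at essentially the minimax rate of its Bayesian counterpart, and we obtain the exact order of the compound regret for bounded Poisson means.
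\end{abstract}

\section{Introduction}

Suppose that we have ten thousand test statistics, and a theorem telling us how well they can be analyzed if the ten thousand effects were drawn independently from a prior. How much of the theorem survives if the effects are simply fixed numbers?

The question goes back to Robbins, who posed the problem of many parallel decisions in two ways. In the \emph{compound decision problem} \citep{robbins51}, the parameters are fixed, and we compete with the best rule that treats each observation separately. In the \emph{empirical Bayes problem} \citep{robbins56}, they are an i.i.d.\ sample from an unknown prior, and we compete with the Bayes rule. The first formulation assumes less, and the second is much easier to analyze. It is well known that compound guarantees imply empirical Bayes guarantees \citep[see][Proposition~3]{pw21}. An analyst who does not believe in the prior needs the converse.

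The local false discovery rate (lfdr) is a case in point. \citet{efron01} defined it as a posterior null probability. For fixed hypotheses $H_1,\dots,H_n$ whose statistics have densities $f^{(1)},\dots,f^{(n)}$, \citet{xsf25} showed that
\begin{equation}\label{eq:lfdr}
\lfdr(z)=\sum_{i:\,H_i\text{ true}}f^{(i)}(z)\Big/\sum_{i=1}^n f^{(i)}(z)
\end{equation}
keeps the main interpretations of that probability. They left open how accurately \eqref{eq:lfdr} can be estimated in finite samples, and asked more broadly whether empirical Bayes guarantees can be turned into compound ones.

Existing answers are mostly tied to a model or a target. \citet{hr55} treated two simple hypotheses, and \citet{jz09} and \citet{ik26} treated normal means under squared error. For estimating one linear functional of the prior, \citet{pw19} showed that the same modulus of continuity governs both formulations. \citet{kpt26} determine sharp empirical Bayes rates in the Poisson and normal models, and note that much less is known about compound upper bounds. Two general tools compare the laws of the data directly. The bound of \citet{df80} treats a subsample as i.i.d., but only if its size is $o(\sqrt n)$, so it turns a rate of $1/n$ into $n^{-1/3}$. \citet{hnw24} and \citet{lh25} bound the $\chi^2$ divergence between a shuffled compound sample and an i.i.d.\ one. Their bounds carry over high-probability statements, but the divergence grows exponentially with the size of the model.

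In this work we compare the regrets themselves. Write $\CD_n$ for the minimax compound regret with $n$ parameters, and $\EB_m$ for the minimax empirical Bayes regret with $m$ training observations. If the model has Shannon capacity $\kappa$, then whatever the loss,
\begin{equation}\label{eq:main}
\EB_{n-1}\;\le\;\CD_n\;\le\;(L+53)\,\EB_{\lfloor n/(4L)\rfloor},\qquad L=\lceil\log_2(2+n\kappa)\rceil .
\end{equation}
For example, $L=O(\log n)$ whenever one observation can be stored in a number of bits polynomial in $n$. The proof does not need the two laws of the data to be close, and it does not need to know what the rate is.

Section~\ref{sec:compare} states this bound, a version with no logarithms for regular models, and a lower bound showing that a logarithmic dependence on the capacity is necessary. Section~\ref{sec:transfer} gives the main argument. Section~\ref{sec:lfdr} deduces finite-sample guarantees for estimating \eqref{eq:lfdr}, Section~\ref{sec:apps} works through examples, and Section~\ref{sec:disc} lists open questions. The remaining proofs are in the Appendix.

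\section{Comparing the two problems}\label{sec:compare}

\subsection{Review of Robbins's two formulations}

Let $\{P_\theta:\theta\in\Theta\}$ be a dominated family on a standard Borel space $\Z$, with densities $f_\theta$. Actions lie in a compact metric space, and the real-valued loss $\ell(\theta,a)$ is continuous in $a$. No bound on the loss enters our inequalities, and the whole problem may depend on $n$. All priors are finitely supported, and all procedures may be randomized.

For a prior $G$, let $P_G=\int P_\theta\,G(d\theta)$. A \emph{rule} $d$ maps one observation to an action. Its risk is $r(d,G)=\E\,\ell(\theta,d(Z))$, where $\theta\sim G$ and $Z\mid\theta\sim P_\theta$. Put
\[
R(G)=\inf_d r(d,G),\qquad \Reg(d,G)=r(d,G)-R(G).
\]
The risk is linear in $G$, so the Bayes risk $R$ is concave. An empirical Bayes procedure $T$ fits a rule to i.i.d.\ observations $Y_{1:m}$ from $P_G$. The minimax regret over a class $\G$ of priors is
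\[
\EB_m=\inf_T\sup_{G\in\G}\E\,\Reg\big(T(Y_{1:m}),G\big).
\]
In the compound problem, $Z_i\sim P_{\theta_i}$ independently for a fixed vector $\theta\in\Theta_n\subseteq\Theta^n$. If $G_\theta$ is the empirical distribution of its coordinates, the best separable procedure has average risk $R(G_\theta)$, and
\[
\CD_n=\inf_\delta\sup_{\theta\in\Theta_n}\Big\{\frac1n\sum_{i=1}^n\E\,\ell\big(\theta_i,\delta_i(Z_{1:n})\big)-R(G_\theta)\Big\}.
\]

Unless we say otherwise, $\G$ contains all priors and $\Theta_n=\Theta^n$. Theorem~\ref{thm:log} also covers the \emph{constrained case}. There $\G$ is any convex class, and $\Theta_n$ consists of the vectors for which every subvector of length at least $n/2$ has its empirical distribution in $\G$. For instance, if $\G=\{G:\int w\,dG\le 1\}$ with $w\ge0$, then $\Theta_n$ contains every $\theta$ with $\int w\,dG_\theta\le1/2$. In both cases $\CD_n\le\EB_0$, so bounds below whose index rounds to zero are trivially true.

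We recall the easy comparison. Suppose $\delta$ has worst-case regret at most $c$. Shuffling the units before applying $\delta$ preserves this bound and makes it symmetric. Then, for every exchangeable random vector $\theta$,
\begin{equation}\label{eq:sym}
\E\,\ell\big(\theta_n,\delta_n(Z_{1:n})\big)\le\E R(G_\theta)+c .
\end{equation}
For i.i.d.\ draws from $G$, concavity gives $\E R(G_\theta)\le R(G)$. Hence $\EB_{n-1}\le\CD_n$.

\subsection{Three results on the converse}

The Shannon capacity and the $\chi^2$ capacity of the model are
\[
\kappa=\sup_{G\in\G}\int\KL(P_\theta\|P_G)\,G(d\theta),\qquad
\kappa_2=\sup_{G\in\G}\int\chi^2(P_\theta\|P_G)\,G(d\theta).
\]
They satisfy $\kappa\le\log|\Z|$ and $\kappa\le\sup_\theta\KL(P_\theta\|Q)$ for any distribution $Q$. Also $\kappa_2\le\int F$ whenever $f_\theta\le F$ for all $\theta$.

\medskip\noindent\textbf{Result 1: A logarithmic price in general.} The first theorem needs only a crude bound on the information in either the observations or the oracle rules.

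\begin{thm}\label{thm:log}
Let $n\ge2$ and $m,L\ge1$ be integers, and allow the constrained case. Suppose that either
\begin{enumerate}
\item[(a)] $B=m\kappa$ and $\eta=\EB_m$, or
\item[(b)] some set of at most $e^B$ rules contains, for every $G\in\G$, a rule with regret at most $\eta$.
\end{enumerate}
Then
\[
\CD_n\le\eta+\Big\{L+20+32B\Big(\frac{2Lm}{n}\Big)^L\Big\}\,\EB_m .
\]
\end{thm}

Taking $m=\lfloor n/(4L)\rfloor$ and $2^L\ge B$ gives $\CD_n\le\eta+(L+52)\EB_m$. In case (a) this yields \eqref{eq:main}. Case (b) applies even if the capacity is infinite, and its $L$ is an \emph{iterated} logarithm of the number of rules.

\medskip\noindent\textbf{Result 2: A constant price in regular models.}

\begin{thm}\label{thm:const}
If $\kappa_2\le D$ for a positive integer $D$, then $\CD_n\le25\,\EB_{\lfloor n/(180D)\rfloor}$.
\end{thm}

This covers finite sample spaces, finite parameter sets, and exponential families over compact subsets of the interior of the natural parameter space. In such models $\CD_n\asymp\EB_n$ for every loss for which $\EB_m=O(\EB_{2m})$.

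\medskip\noindent\textbf{Result 3: The price cannot be avoided.} One might hope that the capacity enters only through our proof. It matters even for testing a simple null under 0--1 loss.

\begin{thm}\label{thm:lower}
There are absolute constants $C,n_0$ with the following property. Let $n\ge n_0$ and $m,L\ge1$ be integers with $(L\log n)^8\le n/m\le n^{1/3}$. Then there is a testing problem with finite $\Theta$ and $\Z$, one null distribution and 0--1 loss, such that
\[
\log\log|\Z|\le3\log n+4L\log(n/m),\qquad \EB_m\le C/L,\qquad \CD_n\ge1/8 .
\]
\end{thm}

With $m=\lceil n^{2/3}\rceil$ and $L=\lceil n^{1/25}\rceil$, we get a problem with $\EB_n\le Cn^{-1/25}$ and $\CD_n\ge1/8$. So although a compound sample is less dispersed than an i.i.d.\ sample, it can be far less useful. Together, Theorems~\ref{thm:log} and~\ref{thm:lower} identify the worst-case price.

\begin{cor}\label{cor:sharp}
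Let $\Gamma(n,m,A)$ be the smallest number such that $\CD_n\le\Gamma\,\EB_m$ in every problem with $\log\log|\Z|\le A$. If $n\ge n_0$, $A\ge6\log n$ and $A^{16}\le n/m\le n^{1/3}$, then, up to absolute constants,
\[
\Gamma(n,m,A)\asymp\frac{A}{\log(n/m)} .
\]
\end{cor}

\subsection{Limitations}

Our theorems transfer guarantees, but the procedure changes. Some change is unavoidable. If $Z_i=\theta_i\in\{1,\dots,n\}$, a procedure that errs only when all the observations are distinct has exponentially small regret under every prior, yet it always fails when $\theta$ is a permutation. Our compound procedure comes from the minimax theorem, and we make no claim that it can be computed efficiently.

Corollary~\ref{cor:sharp} concerns the factor multiplying the regret. We do not know whether the factor $L$ in the sample size in \eqref{eq:main} is needed. Finally, the statistics are independent throughout, and the benchmark is the separable oracle. The gap to the permutation equivariant oracle is a separate question, studied by \citet{gr09} and \citet{lh25}.

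\section{Transferring a guarantee}\label{sec:transfer}

Imagine that the observations arrive in random order, and that an adviser who knows $G_\theta$ gives the analyst a hint. If the hint carries $B$ nats, then at some time in the next $b$ steps it says at most $B/b$ nats about the next observation. At that time the adviser withdraws the hint. In its place she supplies $m$ \emph{simulated i.i.d.} observations from the current predictive distribution. The empirical Bayes guarantee applies exactly to this sample, so the exchange costs at most $\EB_m$. The new hint carries at most $Bm/b$ nats. If $b\ge2m$, then after about $\log B$ rounds the hint is small enough to discard.

The waiting step is the conditioning argument used in correlation rounding and in finite de Finetti theorems \citep{rt12,bgk24}. The idea of trading a learning target for a less informative one appears in the bandit work of \citet{rvr22}. What drives our bound is the alternation between real and simulated data.

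The last step requires a bound on the value of a small amount of information. Call $\bG$ a \emph{random prior} if it takes values in the convex hull of finitely many members of $\G$. Define
\[
\sJ(\bG)=R(\E\bG)-\E R(\bG),\qquad \sI(\bG)=\E\,\KL(P_{\bG}\|P_{\E\bG}).
\]
The first quantity is the gain from learning $\bG$. The second is the mutual information between $\bG$ and one observation.

\begin{lemma}\label{lem:value}
For every random prior and every $m\ge1$, $\;\sJ(\bG)\le\{21+32m\,\sI(\bG)\}\,\EB_m$.
\end{lemma}

\subsection{Hints}

We use the classical minimax theorem \citep[Chapter~2]{lecam86}. For a dominated model, a compact metric action space and a loss continuous in the action, the minimax risk is the supremum of the Bayes risks over finitely supported priors. Apply it to the loss $n^{-1}\sum_i\ell(\theta_i,a_i)-R(G_\theta)$. Since the analyst can shuffle the units, it suffices to bound the Bayes regret when $\theta$ has an arbitrary \emph{exchangeable, finitely supported} law on $\Theta_n$. Fix such a law.

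For $0\le k\le n/2$, let $G_{>k}$ be the empirical distribution of $\theta_{k+1:n}$. The possible values of all the $G_{>k}$ span a polytope $\mathcal P\subseteq\G$. A \emph{hint at time $k$} is a random element $V$ of a standard Borel space that is conditionally independent of $(\theta,Z_{1:n})$ given
\[
\mathcal F_k=\sigma(G_\theta,\theta_{1:k},Z_{1:k}).
\]
It remains a hint at later times. Given $\mathcal F_k$ and $V$, every unit $i>k$ has $\theta_i\sim G_{>k}$ and $Z_i\mid\theta_i\sim P_{\theta_i}$. Given only $(Z_{1:k},V)$, the same therefore holds with the prior
\[
Q_k^V=\E[G_{>k}\mid Z_{1:k},V]\in\mathcal P .
\]
We track the regret with the hint, and the information in the hint about the next observation and about all the remaining ones:
\begin{gather*}
\rho_k(V)=\E R(Q_k^V)-\E R(G_\theta),\\
i_k(V)=I(V;Z_{k+1}\mid Z_{1:k}),\qquad I_k(V)=I(V;Z_{k+1:n}\mid Z_{1:k}).
\end{gather*}

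\begin{lemma}\label{lem:moves}
Let $V$ be a hint at time $k\le n/2$.
\begin{enumerate}
\item[(i)] \textnormal{Waiting.} If $b\ge1$ is an integer with $k+b-1\le n/2$, then some $k'\in\{k,\dots,k+b-1\}$ has $\rho_{k'}(V)\le\rho_k(V)$ and $i_{k'}(V)\le I_k(V)/b$.
\item[(ii)] \textnormal{Simulating.} Some hint $V'$ at time $k$ has $\rho_k(V')\le\rho_k(V)+\EB_m$ and $I_k(V')\le m\,i_k(V)$.
\item[(iii)] \textnormal{Discarding.} The Bayes regret without any hint is at most $\rho_k(V)+\{21+32m\,i_k(V)\}\EB_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The chain rule gives $I_k(V)=\sum_{t=k}^{n-1}I(V;Z_{t+1}\mid Z_{1:t})$, so one of the first $b$ terms is at most $I_k(V)/b$. Since $Q_t^V$ is the conditional law of $\theta_n$ given $(Z_{1:t},V)$, it is a martingale in $t$. By concavity, $\rho_t(V)$ is nonincreasing.

(ii) Conditionally on everything else, draw $Y_1,\dots,Y_m$ i.i.d.\ from $P_{Q_k^V}$, and let $V'=Y_{1:m}$. This is a hint at time $k$. Given $(Z_{1:k},V)$, the $Y_j$ are independent of one another and of $Z_{k+1:n}$. Hence
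\[
I_k(V')\le I(V';V\mid Z_{1:k})\le m\,I(Y_1;V\mid Z_{1:k})=m\,i_k(V),
\]
where the equality holds because $(Z_{1:k},V,Y_1)$ and $(Z_{1:k},V,Z_{k+1})$ have the same law.

Next, $\E[G_{>k}\mid Z_{1:k},V,V']=Q_k^V$, so $Q_k^{V'}=\E[Q_k^V\mid Z_{1:k},V']$. For any empirical Bayes procedure $T$, linearity of the risk gives
\begin{align*}
\E R(Q_k^{V'})\le\E\,r\big(T(V'),Q_k^{V'}\big)&=\E\,r\big(T(V'),Q_k^V\big)\\
&=\E R(Q_k^V)+\E\,\Reg\big(T(V'),Q_k^V\big).
\end{align*}
Given $Q_k^V=G$, the sample $V'$ is i.i.d.\ from $P_G$, and $G\in\G$. The last term is therefore at most the worst-case regret of $T$. Take the infimum over $T$.

(iii) Let $Q_k=\E[G_{>k}\mid Z_{1:k}]$. Conditionally on $Z_{1:k}$, the random prior $Q_k^V$ has mean $Q_k$, and its information $\sI$ averages to $i_k(V)$. By Lemma~\ref{lem:value},
\[
\E R(Q_k)-\E R(G_\theta)\le\rho_k(V)+\{21+32m\,i_k(V)\}\EB_m .
\]
Treat unit $n$ with a nearly optimal rule for $Q_k$. This can be chosen measurably: the priors in $\mathcal P$ live on one finite set, so finitely many rules approximate $R$ uniformly on $\mathcal P$. The resulting risk is arbitrarily close to $\E R(Q_k)$. By exchangeability, the same risk is attainable for every other unit.
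\end{proof}

\subsection{Shrinking the hint}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
There is a hint at time $0$ with $\rho_0\le\eta$ and $I_0\le B$. In case (b), take the index of a rule with regret at most $\eta$ for $G_\theta$. In case (a), the hint $G_\theta$ has $\rho_0=0$ and $i_0\le I(\theta_1;Z_1)\le\kappa$, and we simulate once.

Let $b=\lfloor n/(2L)\rfloor+1$, so that $L(b-1)\le n/2$ and $m/b\le2Lm/n$. Wait $L$ times, simulating between consecutive waits. By Lemma~\ref{lem:moves}(i) and (ii), we reach a time $k\le n/2$ and a hint $V$ with
\[
\rho_k(V)\le\eta+(L-1)\EB_m,\qquad m\,i_k(V)\le B(m/b)^L .
\]
Lemma~\ref{lem:moves}(iii) finishes the proof.
\end{proof}

\section{Estimating the lfdr}\label{sec:lfdr}

Designate some parameters as null, let $\tau(\theta)$ be the indicator that $\theta$ is null, and use the loss $(a-\tau(\theta))^2$ for $a\in[0,1]$. The Bayes rule $d_G(z)=\E_G[\tau(\theta)\mid Z=z]$ is the Bayesian lfdr, and
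\begin{equation}\label{eq:sq}
\Reg(d,G)=\int(d-d_G)^2\,dP_G
\end{equation}
for nonrandomized $d$. Thus $\EB_m$ is the minimax error for estimating the lfdr from $m$ i.i.d.\ statistics. The frequentist lfdr \eqref{eq:lfdr} is $d_{G_\theta}$, and the corresponding error for fixed hypotheses is
\[
\mathsf M_n=\inf_{\widehat{\lfdr}}\ \sup_{\theta\in\Theta^n}\ \E\int\big(\widehat{\lfdr}-\lfdr\big)^2\,dP_{G_\theta}.
\]
This is not a compound regret. The integral evaluates the fitted curve at a new draw from one of the very units used to fit it. Taking the median of three fits removes the difficulty.

\begin{thm}\label{thm:lfdr}
For $n\ge3$, we have $\mathsf M_n\le18\,\CD_{\lfloor n/3\rfloor}$. Consequently, with $L$ as in \eqref{eq:main} and $D$ as in Theorem~\ref{thm:const},
\[
\mathsf M_n\le18(L+53)\,\EB_{\lfloor n/(12L)\rfloor}
\qquad\text{and}\qquad
\mathsf M_n\le450\,\EB_{\lfloor n/(540D)\rfloor}.
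\]
\end{thm}

\begin{remark}
\citet{xsf25} also ask about estimating the full oracle posterior. If $\Theta$ is a bounded interval, let the action be a distribution function $a$, with loss $\int_\Theta(a(u)-1\{\theta\le u\})^2\,du$. The theorem and its proof then hold for the posterior distribution function under integrated squared error, with the median taken separately at each $u$.
\end{remark}

\section{Applications}\label{sec:apps}

\subsection{Example 1: $p$-values}

Let the null be uniform on $[0,1]$, and let the alternatives range over any family of densities. If these are bounded by $M\ge1$, then $\kappa_2\le M$ and $\kappa\le\log M$. Guarantees in the two-groups model, for testing or for estimating the lfdr, then hold for fixed hypotheses at a constant price if $M$ is fixed. The price is logarithmic even if $M=\exp(n^{100})$.

Suppose instead that the densities are nonincreasing but unbounded, so that the capacity may be infinite. Let a false positive cost $\lambda$ and a false negative cost $1$. The oracle rejects on an interval $[0,t]$, and rounding $t$ up to a multiple of $1/n$ costs at most $\lambda/n$. Theorem~\ref{thm:log}(b) applies with $\eta=\lambda/n$ and $B=\log(n+1)$, so $L=O(\log\log n)$.

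\subsection{Example 2: Poisson counts}

Let $P_\theta$ be Poisson with mean $\theta\in[0,h]$, and estimate $\theta^k$ under squared error. The empirical Bayes regret has order $m^{-1}(\log m/\log\log m)^{k+1}$, by \citet[Theorem~2]{pw21} for $k=1$ and \citet[Theorem~1]{kpt26} in general. Both papers deduce the corresponding compound lower bound. Here $\kappa_2\le\sum_{z\ge0}h^z/z!=e^h$, so Theorem~\ref{thm:const} supplies the matching upper bound.

\begin{cor}
For fixed $h>0$ and integer $k\ge1$, $\;n\,\CD_n\asymp(\log n/\log\log n)^{k+1}$.
\end{cor}

\subsection{Example 3: Large models}

If $P_\theta=N(\theta,I_p)$ with $\|\theta\|\le h$, then $\kappa\le h^2/2$ in every dimension. So \eqref{eq:main} holds with $L=O(\log n)$ for any loss, any $p$, and any $h$ polynomial in $n$. By contrast, the $\chi^2$ divergence between the two laws of the data is already $\exp(\Theta(h\sqrt{\log n}))$ when $p=1$ and $\sqrt{\log n}<h\le n^{0.99}$ \citep{lh25}.

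\section{Discussion}\label{sec:disc}

As far as minimax regret is concerned, the assumption that the parameters were sampled from a prior is worth very little. It is worth a constant in regular models, and logarithmic factors unless both a single observation and the oracle rule carry superpolynomially many bits. Three questions seem to us the most pressing.

\begin{itemize}
\item \textbf{Computation.} Can an efficient empirical Bayes procedure always be converted into an efficient compound one?
\item \textbf{Sample size.} Each round of our argument uses fresh observations. Does \eqref{eq:main} hold with $\EB_{\lfloor cn\rfloor}$ for an absolute constant $c>0$?
\item \textbf{Dependence.} Definition \eqref{eq:lfdr} involves only marginal densities. Our argument needs each unit to follow the model conditionally on the other observations, and it would be useful to know how far this can be relaxed.
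\end{itemize}

\appendix
\section{Proofs of technical results}

\paragraph{Notation.} Information is measured in nats unless stated otherwise. In Section~\ref{sec:counter}, $c$ and $C$ are positive absolute constants that may change from line to line.

\begin{proof}[Proof of Lemma~\ref{lem:value}]
Let $\mathcal P\subseteq\G$ be a polytope containing the values of $\bG$. Its members live on one finite set of parameters. Let $P_*$ be the average of $P_\theta$ over that set, and put $\varphi(G)=\KL(P_G\|P_*)$. On $\mathcal P$, the function $R$ is concave and Lipschitz, and $\varphi$ is convex and continuous. Since $\sI(\bG)=\E\varphi(\bG)-\varphi(\E\bG)$, both $\sJ$ and $\sI$ add up in expectation over the steps of a martingale.

\emph{Step 1: two nearby points.} Let $\bG$ be uniform on $\{G_+,G_-\}$, with $m\,\sI(\bG)\le1/8$. Apply Pinsker's inequality to each of $P_{G_\pm}^{m}$ against $P_{\E\bG}^m$. It shows that the total variation distance between $P_{G_+}^m$ and $P_{G_-}^m$ is at most $\sqrt{2m\,\sI(\bG)}\le1/2$. Every rule satisfies
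\[
\Reg(d,G_+)+\Reg(d,G_-)=2r(d,\E\bG)-R(G_+)-R(G_-)\ge2\sJ(\bG).
\]
Integrating against the minimum of the two product measures gives $\sJ(\bG)\le2\EB_m$.

\emph{Step 2: any two points.} If $\bG$ takes two values, we claim that
\begin{equation}\label{eq:two}
\sJ(\bG)\le\{4+16m\,\sI(\bG)\}\,\EB_m .
\end{equation}
Run a random walk on the segment between the two values, starting at $\E\bG$ and stopping at the endpoints. Each step goes left or right by the same distance, with equal probabilities. The distance is the largest for which the step stays in the segment and has $\sI\le1/(8m)$.

By continuity, each step either has $\sI=1/(8m)$ or stops the walk with probability at least $1/2$. By convexity, the expectation of $\varphi$ along the walk never exceeds $\E\varphi(\bG)$. So the expected number of steps of the first kind is at most $8m\,\sI(\bG)$. The expected number of the second kind is at most $2$. Thus the walk stops almost surely. Its final position has the law of $\bG$, because its mean is preserved. Summing Step~1 over the steps gives \eqref{eq:two}.

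\emph{Step 3: the general case.} Given $\bG$, draw $Y_{1:m}$ i.i.d.\ from $P_{\bG}$. Then $I(\bG;Y_{1:m})\le m\,\sI(\bG)$. For every $T$ we have $\E R(\E[\bG\mid Y_{1:m}])\le\E\,r(T(Y_{1:m}),\bG)$, so the left side is at most $\E R(\bG)+\EB_m$. Fix $\xi>0$, and let $V$ be the cell containing $\E[\bG\mid Y_{1:m}]$ in a sufficiently fine finite partition of $\mathcal P$. Then
\begin{equation}\label{eq:V}
I(\bG;V)\le m\,\sI(\bG),\qquad \E R(\E[\bG\mid V])\le\E R(\bG)+\EB_m+\xi .
\end{equation}
We now use the strong functional representation lemma of \citet[Theorem~1]{le18}. If $I(\bG;V)$ equals $x$ bits, it provides a variable $U$ independent of $\bG$, such that $V$ is a function of $(\bG,U)$ and $H(V\mid U)\le x+\log_2(x+1)+4$ bits. Given $U$, encode $V$ by a Huffman code. The expected length is at most
\[
x+\log_2(x+1)+5\le5+4m\,\sI(\bG).
\]
Reveal $U$, and then the bits of the codeword one at a time. The conditional means of $\bG$ form a martingale from $\E[\bG\mid U]=\E\bG$ to $\bG'=\E[\bG\mid U,V]$. Each step takes at most two values given the past, and $\sI(\bG')\le\sI(\bG)$ by convexity. Summing \eqref{eq:two} over the steps,
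\[
R(\E\bG)-\E R(\bG')\le\big\{4\big(5+4m\,\sI(\bG)\big)+16m\,\sI(\bG)\big\}\EB_m .
\]
By concavity, $\E R(\bG')\le\E R(\E[\bG\mid V])$. Combine this with \eqref{eq:V} and let $\xi\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
We may assume $m=\lfloor n/(180D)\rfloor\ge1$. Put $k=3m$ and work in the setting of Section~\ref{sec:transfer}. We construct a hint with only three values. In Steps 1 and 2 we condition on $G_\theta=G$, so that $\theta_j=\vartheta_{\pi(j)}$ for a fixed vector $\vartheta$ and a uniform permutation $\pi$.

\emph{Step 1: a second moment bound.} We follow the orthogonal expansion of \citet{hnw24}, with a cruder estimate of its terms. Let $u_i=dP_{\vartheta_i}/dP_G-1$, so that $\sum_iu_i=0$ and $\int u_i\,dP_G=0$. The density of $Z_{1:k}$ with respect to $P_G^k$ is
\[
\Lambda=\sum_{S\subseteq[k]}\Lambda_S,\qquad \Lambda_S(z)=\E_\pi\prod_{j\in S}u_{\pi(j)}(z_j),
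\]
and the terms are orthogonal in $L^2(P_G^k)$. For $|S|=s\ge1$, the quantity $n(n-1)\cdots(n-s+1)\Lambda_S$ is the coefficient of $\prod_{j\in S}t_j$ in
\[
\prod_{i=1}^n\Big(1+\sum_{j\in S}t_ju_i(z_j)\Big).
\]
Let $\sigma_j^2=\sum_iu_i(z_j)^2$. If $\sigma_j=0$ for some $j\in S$, then $\Lambda_S=0$. Otherwise take complex $t_j$ with $|t_j|=1/(\sigma_j\sqrt s)$. Since $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$ and $\sum_iu_i=0$, the product has modulus at most $e^{s/2}$. Cauchy's estimate gives $|\Lambda_S|\le(2/n)^s(es)^{s/2}\prod_{j\in S}\sigma_j$.

Under $P_G^k$, the $\sigma_j^2$ are independent with mean at most $nD$. Using $\binom ks\le(ek/s)^s$ and $kD/n\le1/60$, we get
\[
\int\Lambda^2\,dP_G^k\le\sum_{s\ge0}\Big(\frac{4e^2kD}{n}\Big)^s\le2 .
\]

\emph{Step 2: the best of three rules.} Let $\e>\EB_m$, and let $T$ have worst-case regret at most $\e$. Apply $T$ to three disjoint blocks of $Z_{1:k}$, each of size $m$, to obtain rules $T_1,T_2,T_3$. Let $V$ be the first index minimizing $\Reg(T_v,G)$, and let $W$ be the minimum. Under $P_G^k$, independence and Markov's inequality give $\P(W>t)\le(\e/t)^3$, so $\int W^2\,dP_G^k\le3\e^2$. By Step~1 and Cauchy--Schwarz, $\E W\le\sqrt6\,\e$ under the true law.

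We need the risk on the remaining units. Let $G_{\le k}$ be the empirical distribution of $\theta_{1:k}$. Since $G=\frac knG_{\le k}+(1-\frac kn)G_{>k}$ and $r(T_V,G_{\le k})\ge R(G_{\le k})$,
\[
\Big(1-\frac kn\Big)\big\{r(T_V,G_{>k})-R(G)\big\}\le W+\frac kn\big\{R(G)-R(G_{\le k})\big\}.
\]
The variance formula for sampling without replacement gives $\sI(G_{\le k})\le\E\chi^2(P_{G_{\le k}}\|P_G)\le D/k$. By Lemma~\ref{lem:value}, the last term above has mean at most $(21k/n+32mD/n)\e$. Therefore
\[
\E\,r(T_V,G_{>k})-R(G)\le\tfrac{60}{59}\big(\sqrt6+\tfrac{21}{60}+\tfrac{32}{180}\big)\e\le3.1\,\e .
\]

\emph{Step 3: removing the hint.} The index $V$ is a function of $(G_\theta,Z_{1:k})$, so it is a hint at time $k$. The rule $T_V$ is a function of $(Z_{1:k},V)$, so $\rho_k(V)\le3.1\e$. Also $I_k(V)\le\log3$. Wait with $b=40m$, and then discard. By Lemma~\ref{lem:moves}, the Bayes regret is at most $(3.1+21+0.8\log3)\e\le25\e$.
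\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lfdr}]
Let $s=\lfloor n/3\rfloor$ and $c>\CD_s$. Take a symmetric procedure $\delta$ for $s$ units with worst-case regret at most $c$. By convexity of the loss, we may take it to be nonrandomized. Choose disjoint uniformly random ordered sets $S_1,S_2,S_3\subset[n]$ of size $s-1$. Put $\hat d_j(z)=\delta_s(Z_{S_j},z)$, and let $\widehat{\lfdr}$ be the pointwise median of $\hat d_1,\hat d_2,\hat d_3$.

Fix $\theta$ and write $G=G_\theta$. Let $G_j$ be the empirical distribution of the parameters outside $S_j$. Apply \eqref{eq:sym} to $s$ coordinates of $\theta$ sampled without replacement. By concavity,
\[
\E\,r(\hat d_j,G_j)\le R(G)+c .
\]
Now apply \eqref{eq:sym} to $s$ coordinates sampled with replacement, whose empirical distribution we call $\hat G$. The left side of \eqref{eq:sym} is then at least $R(G)$, so $\E R(\hat G)\ge R(G)-c$.

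As in \citet{hoeffding63}, we can generate the sample with replacement by drawing its pattern of repeats and filling the pattern with distinct random indices from $S_j^c$. Then $\E[\hat G\mid S_j]=G_j$, and so $\E R(G_j)\ge\E R(\hat G)\ge R(G)-c$. Since also $\E\,r(d_G,G_j)=R(G)$, we obtain
\[
\E\,\Reg(\hat d_j,G_j)\le2c,\qquad \E\,\Reg(d_G,G_j)\le c .
\]
By \eqref{eq:sq} and the triangle inequality, $\E\int(\hat d_j-d_G)^2\,dP_{G_j}\le(1+\sqrt2)^2c\le6c$.

Each index $i$ lies outside at least two of the sets $S_j$, and the median of three numbers lies between any two of them. Hence, for every $i$,
\[
\big(\widehat{\lfdr}-d_G\big)^2\le\sum_{j:\,i\notin S_j}(\hat d_j-d_G)^2 .
\]
Integrate against $P_{\theta_i}/n$ and sum over $i$. The error is at most $\sum_j\E\int(\hat d_j-d_G)^2\,dP_{G_j}\le18c$. The other two bounds follow from Theorems~\ref{thm:log}(a) and~\ref{thm:const}.
\end{proof}

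\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Write $q=n/m$, and note that $A/\log q\ge18$. For the lower bound, apply Theorem~\ref{thm:lower} with $L=\lfloor A/(8\log q)\rfloor$. This is allowed because $(L\log n)^8\le A^{16}\le q$, and it gives $\log\log|\Z|\le A$.

For the upper bound, apply Theorem~\ref{thm:log}(a) with $L=\lceil4A/\log q\rceil$. Here $B=m\kappa\le e^{2A}$ and $2L\le\sqrt q$, so $B(2L/q)^L\le1$. Thus $\Gamma\le L+53$.
\end{proof}

\subsection{Counterexample to a model-free comparison}\label{sec:counter}

An i.i.d.\ sample from a prior with $n$ atoms contains repeated draws of the same parameter, while a compound sample need not. \citet{gpsv23} exploit this difference in distribution testing. We use secret sharing, in the spirit of \citet{shamir79}, to hide the oracle rule so that only repeats reveal it. One layer of hiding is not enough, since a prior could average over the masks and make the i.i.d.\ problem hard too. We therefore stack $L$ layers, each of which reveals all those below it. Under any prior, an i.i.d.\ sample then misses only about one layer.

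\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $q=n/m$, $K=\lceil n/q^3\rceil$ and $N=K\lceil n/K\rceil$. Then
\[
m\ge q^2,\qquad K\le2m/q^2,\qquad n\le N\le2n,\qquad N/K\le q^3+1 .
\]
For $0\le j\le L$, let $w_j=(n+4)(1+N/K)^j$ and $\nu_j=Kw_j$, so that $\nu_{j+1}=\nu_j+Nw_j$. Let $\K_j$ be the field with $2^{w_j}$ elements. For $s\in\{0,1\}^{\nu_L}$, write $s^j$ for its prefix of length $\nu_j$. For $j<L$, read $s^j$ as a vector in $\K_j^K$, and read the next $Nw_j$ bits as \emph{masks} $u_{j,1},\dots,u_{j,N}\in\K_j$.

\emph{The model.} There is one null, and one alternative $(i,s)$ for each \emph{tag} $i\in[N]$ and each string $s$. Under the null distribution $P_0$ we observe a \emph{probe} $(j,x,y)$. Its level $j$ is uniform on $\{0,\dots,L-1\}$, and then $(x,y)$ is uniform on $\{0,1\}^{\nu_j}\times\{0,1\}$. Under $(i,s)$, a fair coin decides between two kinds of observation:
\begin{itemize}
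\item a probe, with $j$ and $x$ as before but $y=x\cdot s^j\bmod2$;
\item a \emph{share} $\big(i,(a_j,v_j)_{j<L}\big)$, where the $a_j\in\K_j^K$ are independent and uniform, and $v_j=u_{j,i}+\langle a_j,s^j\rangle$.
\end{itemize}
We have $|\Z|\le2^{5L\nu_L}$ and $\nu_L\le n(n+4)(q^3+2)^L$. This gives the stated bound on $\log\log|\Z|$ for large $n$.

For $t\in\{0,1\}^{\nu_j}$, define $\psi_t=(-1)^{y+x\cdot t}$ on probes of level $j$. Under $P_0$, conditionally on the level, these functions are orthonormal with mean zero. On probes, the alternative $(i,s)$ has density $\frac12(1+\psi_{s^j})$ with respect to $P_0$.

\emph{The compound regret is large.} Draw $s$ uniformly. Independently for each $i\le n$, let $\theta_i$ be null with probability $1/3$, and $(i,s)$ otherwise. The rule that rejects on shares and on probes with $y=x\cdot s^j$ errs only on nulls, and then with probability $1/2$. So $\E R(G_\theta)\le1/6$.

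For every unit, generate its null status, its coin, a null probe, and a share from $(i,s)$, whether or not these are used. Call this collection $W$. Its only components that involve $s$ are the values $v_j$ in the shares. Condition on all the other components. The $n$ units have distinct tags, so their level-$j$ values are jointly uniform given $s^j$. Moreover, $s^0$ and all values at lower levels are functions of $s^j$. By induction on $j$, the collection $W$ is independent of $s^0$.

The data can be generated from $W$ and $n$ further bits, namely $x\cdot s^j$ for each unit's probe. No function of the data can therefore guess $s^0$ with probability above $2^{n-\nu_0}\le1/16$. The same holds for every $s^j$, since $s^j$ determines $s^0$.

Fix a unit $i$. Let $p_j$ be the conditional law of $s^j$ given the other observations, and put $\beta=\sum_tp_j(t)\psi_t$ on probes of level $j$. Then $\int\beta\,dP_0=0$, and
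\[
\E\int\beta^2\,dP_0=\frac1L\sum_{j<L}\E\sum_tp_j(t)^2\le\frac1L\sum_{j<L}\E\max_tp_j(t)\le\frac1{16}.
\]
Given the other observations, unit $i$ produces a null probe with density $1/3$, and a non-null probe with density $(1+\beta)/3$, both with respect to $P_0$. So any decision for this unit errs with probability at least
\[
\frac13\,\E\int\min(1,1+\beta)\,dP_0=\frac13\Big(1-\frac12\,\E\int|\beta|\,dP_0\Big)\ge\frac7{24}.
\]
Hence $\CD_n\ge7/24-1/6=1/8$.

\emph{The empirical Bayes regret is small.} Fix any prior $G$, and let $\gamma=L^{-2}$. For $0\le j\le L$, put $g_j(t)=G\{(i,s):s^j=t\}$. Call a string $t$ of level $j$ \emph{heavy} if $g_j(t)\ge\gamma$. Call it \emph{covered} if it has a heavy extension at level $j+1$. Split the sample into two parts of size $m'=\lfloor m/2\rfloor$.

From the first part, build a list $\mathcal L_j$ for each $j<L$ as follows. For every choice of $K$ pairs of shares, form the $K$ equations $\langle a_j-a_j',t\rangle=v_j-v_j'$. If they have a unique solution $t$, add it to the list. Thus $|\mathcal L_j|\le m^{2K}$.

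We claim that, with probability at least $1-C/L$, every covered string is listed. Fix a heavy string $t'$ at level $j+1$. Let $\alpha_i$ be the probability that a draw is a share with tag $i$ whose parameter has $s^{j+1}=t'$. Then $\sum_i\alpha_i\ge\gamma/2$. With $\alpha=\gamma/(4N)$, it follows that $\sum_i\lfloor\alpha_i/\alpha\rfloor\ge N$. Using auxiliary randomization in the analysis, we can therefore find $N$ disjoint cells of probability exactly $\alpha$, each consisting of such shares with a single tag.

Let $M$ be the number of cells that are hit at least twice. Since $m'\alpha\le1/8$, for large $n$ we have
\[
\E M\ge cN(m\alpha)^2\ge\frac{cm}{qL^4}\ge2K .
\]
Increasing functions of distinct multinomial counts are negatively correlated \citep{jp83}, so $\operatorname{Var}M\le\E M$. By Chebyshev's inequality, $\P(M<K)\le4/\E M\le CL^4/q$.

If $M\ge K$, take the first two shares from each of the first $K$ such cells. Within each pair the level-$j$ masks cancel, so the level-$j$ prefix of $t'$ solves the equations. The $K$ differences $a_j-a'_j$ are independent and uniform. They are linearly independent except with probability at most $2/|\K_j|\le2^{-n}$. There are at most $L^3$ heavy strings at levels $1,\dots,L$, and $L^3(CL^4/q+2^{-n})\le C/L$. This proves the claim.

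For $t\in\mathcal L_j$, let $\tilde g_j(t)$ be the average over the second part of $2L\,\psi_t\,1\{\text{probe of level }j\}$. It is unbiased for $g_j(t)$. By Hoeffding's inequality, all these estimates are within $\gamma$ of their targets, except with probability at most
\[
2L\,m^{2K}\exp\{-m'/(8L^6)\}\le C/L .
\]
Here we used $K\le2m/q^2$ and $m\ge q^2\ge(L\log n)^{16}$. Set $\hat g_j(t)=\tilde g_j(t)$ if $t$ is listed and $\tilde g_j(t)\ge2\gamma$, and set $\hat g_j(t)=0$ otherwise.

Suppose both good events occur. If $\hat g_j(t)\ne0$, the error is at most $\gamma\le g_j(t)$. If $\hat g_j(t)=0$, then either $g_j(t)<3\gamma$, or $t$ is heavy and not covered. So outside the last case, the squared error is at most $3\gamma g_j(t)$, and
\[
\|\hat g_j-g_j\|_2\le\sqrt{3\gamma}+\sum_{t\text{ heavy, not covered}}g_j(t).
\]
Every lower-level prefix of a heavy string is covered. Among the heavy uncovered strings, none is therefore a prefix of another, and their masses sum to at most $1$ \emph{over all levels together}. It follows that $L^{-1}\sum_{j<L}\|\hat g_j-g_j\|_2\le(\sqrt3+1)/L$.

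Finally, let $\pi_0$ be the null mass of $G$. The Bayes rule rejects on all shares. On probes, it rejects where the non-null density exceeds the null density, that is, where
\[
h=\frac{1-\pi_0}{2}-\pi_0+\frac12\sum_tg_j(t)\psi_t
\]
is positive. The constant term equals $3P_G(\text{share})-1$, which the frequency of shares estimates with mean absolute error at most $C/\sqrt m$. Let $\hat h$ be the plug-in estimate, and reject on shares and on $\{\hat h>0\}$. The regret of this rule is the $P_0$-integral of $|h|$ over the probes where it disagrees with the Bayes rule. That is at most $\min\{1,\int|\hat h-h|\,dP_0\}$. By orthonormality of the $\psi_t$, the expected regret is at most
\[
\frac C{\sqrt m}+\frac{\sqrt3+1}{2L}+\frac CL\le\frac CL .
\]
The procedure does not depend on $G$, so $\EB_m\le C/L$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Berta et al.(2024)]{bgk24} Berta, M., Gavalakis, L. and Kontoyiannis, I. (2024). A third information-theoretic approach to finite de Finetti theorems. \emph{IEEE International Symposium on Information Theory}.

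\bibitem[Diaconis and Freedman(1980)]{df80} Diaconis, P. and Freedman, D. (1980). Finite exchangeable sequences. \emph{Ann. Probab.} 8, 745--764.

\bibitem[Efron et al.(2001)]{efron01} Efron, B., Tibshirani, R., Storey, J. D. and Tusher, V. (2001). Empirical Bayes analysis of a microarray experiment. \emph{J. Amer. Statist. Assoc.} 96, 1151--1160.

\bibitem[Garg et al.(2023)]{gpsv23} Garg, S., Pabbaraju, C., Shiragur, K. and Valiant, G. (2023). Testing with non-identically distributed samples. arXiv:2311.11194.

\bibitem[Greenshtein and Ritov(2009)]{gr09} Greenshtein, E. and Ritov, Y. (2009). Asymptotic efficiency of simple decisions for the compound decision problem. \emph{IMS Lecture Notes Monogr. Ser.} 57, 266--275.

\bibitem[Han and Niles-Weed(2024)]{hnw24} Han, Y. and Niles-Weed, J. (2024). Approximate independence of permutation mixtures. arXiv:2408.09341.

\bibitem[Hannan and Robbins(1955)]{hr55} Hannan, J. F. and Robbins, H. (1955). Asymptotic solutions of the compound decision problem for two completely specified distributions. \emph{Ann. Math. Statist.} 26, 37--51.

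\bibitem[Hoeffding(1963)]{hoeffding63} Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 13--30.

\bibitem[Ignatiadis and Kankanala(2026)]{ik26} Ignatiadis, N. and Kankanala, S. (2026). Compound decisions and empirical Bayes via Bayesian nonparametrics. arXiv:2602.20115.

\bibitem[Joag-Dev and Proschan(1983)]{jp83} Joag-Dev, K. and Proschan, F. (1983). Negative association of random variables with applications. \emph{Ann. Statist.} 11, 286--295.

\bibitem[Kang et al.(2026)]{kpt26} Kang, B., Polyanskiy, Y. and Teh, A. (2026). Function estimation in the empirical Bayes setting. arXiv:2601.18689.

\bibitem[Le Cam(1986)]{lecam86} Le Cam, L. (1986). \emph{Asymptotic Methods in Statistical Decision Theory}. Springer.

\bibitem[Li and El Gamal(2018)]{le18} Li, C. T. and El Gamal, A. (2018). Strong functional representation lemma and applications to coding theorems. \emph{IEEE Trans. Inform. Theory} 64, 6967--6978.

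\bibitem[Liang and Han(2025)]{lh25} Liang, Y. and Han, Y. (2025). Sharp mean-field analysis of permutation mixtures and permutation-invariant decisions. arXiv:2509.12584.

\bibitem[Polyanskiy and Wu(2019)]{pw19} Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

\bibitem[Polyanskiy and Wu(2021)]{pw21} Polyanskiy, Y. and Wu, Y. (2021). Sharp regret bounds for empirical Bayes and compound decision problems. arXiv:2109.03943.

\bibitem[Raghavendra and Tan(2012)]{rt12} Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{ACM--SIAM Symposium on Discrete Algorithms}.

\bibitem[Robbins(1951)]{robbins51} Robbins, H. (1951). Asymptotically subminimax solutions of compound statistical decision problems. \emph{Proc. Second Berkeley Symp. Math. Statist. Probab.}

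\bibitem[Robbins(1956)]{robbins56} Robbins, H. (1956). An empirical Bayes approach to statistics. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}

\bibitem[Russo and Van Roy(2022)]{rvr22} Russo, D. and Van Roy, B. (2022). Satisficing in time-sensitive bandit learning. \emph{Math. Oper. Res.} 47, 2815--2839.

\bibitem[Shamir(1979)]{shamir79} Shamir, A. (1979). How to share a secret. \emph{Comm. ACM} 22, 612--613.

\bibitem[Xiang et al.(2025)]{xsf25} Xiang, D., Soloff, J. A. and Fithian, W. (2025). A frequentist local false discovery rate. arXiv:2502.16005.

\end{thebibliography}

\end{document}
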